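\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fv}{\mathfrak v}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}\newcommand{\cW}{\mathcal W}\newcommand{\cR}{\mathcal R}
\newcommand{\sK}{\mathscr K}\newcommand{\sD}{\mathscr D}\newcommand{\sE}{\mathscr E}
\newcommand{\ep}{\varepsilon}\newcommand{\vp}{\varphi}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
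\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Integer points on affine symmetric varieties]{Effective count of integer points on affine symmetric varieties without the finite volume assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integer points in norm balls on every affine symmetric variety over $\Q$, and more generally the points of a congruence orbit on an affine wavefront variety. The stabilizer may have rational characters, in which case the relevant homogeneous measure is infinite. For any norm, the count with a sharp cutoff is $T^\sigma p(\log T)+O(T^{\sigma-\delta})$ for a nonzero polynomial $p$. We derive this from an asymptotic expansion for the translates of the infinite measure. The only analytic input is effective mixing.
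\end{abstract}

\maketitle

\section{Introduction}

How many integer points of norm at most $T$ lie on an affine homogeneous variety $\bG/\bH$? Duke--Rudnick--Sarnak \cite{DRS} and Eskin--McMullen \cite{EM} answered this question for symmetric varieties by studying the translates $gH\Gamma/\Gamma$ in $G/\Gamma$. Benoist--Oh \cite{BO} then obtained a power-saving error term from effective mixing. The geometric fact behind the mixing method, the wavefront lemma, holds on a larger class of spherical varieties \cite{SV,KKSS}, and counting on this class is studied in \cite{KSS}. More general stabilizers require unipotent dynamics \cite{EMS}, which has been made effective for tori in many groups of rank at most two \cite{Sa}.

These results assume that $\bH$ has no nontrivial $\Q$-character, that is, that $H\Gamma/\Gamma$ has finite volume. The assumption excludes familiar varieties, such as that of idempotent matrices of a given rank. Without it, the count need not be asymptotic to the volume. Main terms for some infinite orbits of tori were found in \cite{SZ,Zh19}.

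The effective theory in infinite volume has been developed for the basic example $\mathrm{SL}_2/\mathbb G_m$, the split ternary quadric. Oh--Shah \cite{OS} found its main term, of order $T\log T$. Kelmer--Kontorovich \cite{KK} used Eisenstein series to obtain a second term and a power saving. Recently Zhang \cite{Zh26} treated this quadric over a number field $k$. He obtained a smoothed count from mixing, and deduced the sharp count for $\mathrm{SL}_2(\mathcal O_k)$ from the continuation of Eisenstein series. He proposes removing the finiteness assumption from \cite{BO} as a goal, and asks whether mixing alone can give an effective count.

We remove the assumption for all symmetric varieties, and for all affine wavefront varieties, and we show that mixing suffices for the sharp count. Varieties that are not wavefront are not treated, and we do not try to optimize the power saved.

\subsection{Notations}

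For an algebraic group $\bG$, we write $G$ for the identity component of $\bG(\R)$ and $\fg$ for its Lie algebra.
\begin{itemize}
\item $\bG$ is a connected semisimple $\Q$-group, and $\bH$ is a connected reductive $\Q$-subgroup with $G/H$ noncompact. The lattice $\Gamma$ is the intersection of $G$ with a congruence subgroup. Put $Y=G/\Gamma$ and $\Gamma_H=\Gamma\cap H$.

\item $\mathbf S$ is the maximal $\Q$-split central torus of $\bH$, and $r=\dim\mathbf S$. Then $H=S\times H^1$, where $H^1$ is the common kernel in $H$ of the $\Q$-characters, and $\Gamma_H$ is a lattice in $H^1$. We give $H/\Gamma_H$ the product of a Lebesgue measure $ds$ on $\fs$ and the invariant probability measure on $H^1/\Gamma_H$. It is infinite exactly when $r>0$. We give $Y$ its invariant probability measure, and $G/H$ the compatible measure $m$.

\item Fix a maximal $\R$-split torus $\mathbf A$ of $\bG$, with simple roots $\Delta$ and dual basis $(\varpi_\alpha)$ of $\mathfrak a$. For $t\in[0,\infty)^\Delta$ put $a_t=\exp(\sum t_\alpha\varpi_\alpha)$ and $|t|=\sum t_\alpha$. Let $P$ be the minimal parabolic subgroup containing $A$ and the \emph{negative} root spaces, so that $\Ad(a_t)|_\fp$ is bounded.

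\item $\fg=\bigoplus_q\fg^{(q)}$ is the decomposition into $\Q$-simple ideals. Put $\fs^{(q)}=\fs\cap\fg^{(q)}$ and $r_q=\dim\fs^{(q)}$. We write $t^{(q)}$ for the coordinates of $t$ that belong to $\fg^{(q)}$.

\item For $X\in\fg$ put $X\vp(x)=\frac{d}{d\ep}\big|_{\ep=0}\vp(e^{\ep X}x)$. Let $\norm{\vp}_k$ be the sum of the suprema of the derivatives of order at most $k$, taken in a fixed basis of $\fg$.

\item The small positive constants $c,\delta$ and the large constants $C,k$ may change from line to line. They and the implied constants do not depend on $t$ or on the test function. We write $\ll_\sK$ when the implied constant depends on a compact set $\sK\subset Y$ containing the support of the test function.
\end{itemize}

We call $G/H$ \emph{wavefront} if there are a compact set $\Omega\subset G$ and a finite set $\cW\subset G$ such that
\begin{equation}\label{W}
G=\Omega\,\{a_t:t\in[0,\infty)^\Delta\}\,\cW H,\qquad \fg=\fp+\Ad(w)\fh\quad\text{for all }w\in\cW .
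\end{equation}
This is the polar decomposition of a wavefront real spherical space; see \cite{KKSS} and \cite[Section 3]{KSS}. Every symmetric space is wavefront. Other examples are $\mathrm G_2/\mathrm{SL}_3$, the triple spaces $\mathrm{SO}(n,1)^3/\mathrm{SO}(n,1)$, and $(\mathrm{PGL}_n\times\mathrm{PGL}_{n+1})/\mathrm{GL}_n$, which has $r=1$. We assume \eqref{W} throughout.

\subsection{Counting}

Let $V$ be a real representation of $\bG$ with an arbitrary norm. Let $v\in V$ be an $H$-fixed vector such that the map $gH\mapsto gv$ is proper. Put
\[
B_T=\{gH:\norm{gv}\le T\},\qquad N(T)=\#\{\gamma\in\Gamma/\Gamma_H:\norm{\gamma v}\le T\},
\]
and define the weight
\[
\ell(gH)=\prod_q\Big(\log\big(2+\norm{\Ad(g)|_{\fs^{(q)}}}\big)\Big)^{r_q}.
\]

\begin{thm}\label{count}
Let $G/H$ be wavefront. There are a rational number $\sigma\ge0$, nonzero polynomials $p,p_0$, and $\delta>0$ such that
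\[
N(T)=T^\sigma p(\log T)+O(T^{\sigma-\delta}),\qquad m(B_T)=T^\sigma p_0(\log T)+O(T^{\sigma-\delta}).
\]
The degree of $p$ is determined by $N(T)\asymp\int_{B_T}\ell\,dm$. If $\bG$ is $\Q$-simple, then $\deg p=\deg p_0+r$.
\end{thm}

On a closed orbit in a $\Q$-representation, the integer points form finitely many orbits of a congruence subgroup \cite{BHC}. Summing over these orbits gives the following.

\begin{cor}
Let $\mathbf X\subset\mathbb A^n$ be a closed orbit of a $\Q$-representation of $\bG$, with symmetric stabilizers and $\mathbf X(\Z)\neq\emptyset$. For every norm on $\R^n$ there are $\sigma\in\Q_{\ge0}$, a polynomial $p\ne0$ and $\delta>0$ such that
\[
\#\{x\in\mathbf X(\Z):\norm x\le T\}=T^\sigma p(\log T)+O(T^{\sigma-\delta}).
\]
\end{cor}

For example, let $0<j<n$. The number of idempotent integer $n\times n$ matrices of rank $j$ and norm at most $T$ is
\[
T^{j(n-j)}(c_1\log T+c_0)+O(T^{j(n-j)-\delta}),\qquad c_1>0 .
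\]
Indeed $r=1$, and the Iwasawa decomposition gives $m(B_T)\asymp T^{j(n-j)}$. Number fields are covered by restriction of scalars. A product of Euclidean norms over the infinite places is a Euclidean norm on a tensor product. Hence Theorem \ref{count} also gives the sharp form of the count in \cite{Zh26} for every congruence subgroup.

\subsection{Equidistribution of infinite homogeneous measures}

For $\vp\in C_c^\infty(Y)$ define a function on $G/H$ by
\[
F_\vp(g)=\int_{H/\Gamma_H}\vp(gh\Gamma)\,dh .
\]

\begin{thm}\label{holder}
There are $k$ and $\kappa>0$ with the following property. For $w\in\cW$ and $\vp\in C_c^\infty(Y)$ supported in $\sK$,
\[
F_\vp(\omega a_tw)=\sum_{\nu\in\{0,\dots,r\}^\Delta}t^\nu\,f_{w,\nu}\big(\omega,(e^{-t_\alpha})_{\alpha\in\Delta}\big)\qquad(\omega\in\Omega,\ t\in[0,\infty)^\Delta),
\]
where each $f_{w,\nu}$ is a function on $\Omega\times[0,1]^\Delta$ with $\kappa$-H\"older norm $\ll_\sK\norm{\vp}_k$.
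\end{thm}

The expansion holds uniformly up to the walls of the chamber, where the translates may focus on intermediate subgroups.

For symmetric varieties it can be made explicit. Suppose that $\bG$ is $\Q$-simple, $\bH$ is symmetric and $r>0$. We show in Appendix \ref{appB} that $r=1$ and $\fg=\fn^-\oplus\fh\oplus\fn^+$. Here $\fs$ can be identified with $\R$ so that $e^s$ acts on $\fn^\pm$ by the scalar $e^{\mp s}$, and we normalize $ds$ accordingly. Let $d=\dim\fn^\pm$, let $u_\pm$ span $\bigwedge^d\fn^\pm$, and fix a Euclidean norm on $\bigwedge^d\fg$.

\begin{thm}\label{explicit}
In this situation there are smooth functions $\sD^\pm_\vp$ on the compact spaces $G/HN^\pm$, depending linearly on $\vp\in C_c^\infty(Y)$, such that
\[
F_\vp(g)=\frac1d\log\big(\norm{gu_+}\norm{gu_-}\big)\int_Y\vp+\sD_\vp^+(g)+\sD_\vp^-(g)+O\big(\norm{\vp}_k\norm{gv}^{-\delta}\big).
\]
Consequently $N(T)\sim\frac1d\int_{B_T}\log(\norm{gu_+}\norm{gu_-})\,dm$.
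\end{thm}

For $\mathrm{SL}_2$ over a number field, and for test functions invariant under a maximal compact subgroup, this expansion is the equidistribution theorem of \cite{Zh26}.

\subsection{Outline of the paper}

We deduce the count from Theorem \ref{holder} in Section \ref{s-count}. The smoothing is removed by showing that the polynomials attached to finer and finer smoothings form a Cauchy sequence.

To prove Theorem \ref{holder} we do not identify the limit measures on the various boundary faces. We show instead that $r+1$ derivatives in $t_\alpha$ make $F_\vp$ exponentially small in $t_\alpha$ (Section \ref{s-holder}). After an average over a small piece of $H$, the translated test function has bounded derivatives. Each chamber of $\fs$ runs into a cusp, and deep in that cusp the function is close to a constant term (Section \ref{s-cusp}). Mixing on the corresponding Levi subgroup shows that $\partial/\partial t_\alpha$ acts on this constant term like a derivative along $\fs$ (Section \ref{s-levi}). Each integration by parts then lowers the dimension of the domain in $\fs$ by one. Section \ref{s-order} determines the order of magnitude. Appendix \ref{appendixA} contains the volume asymptotics, and Appendix \ref{appB} proves Theorem \ref{explicit}.

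Several ideas come from earlier work. Expressing effective equidistribution as H\"older continuity at corners is due to Zhang \cite{Zh26}, and a leading-order version of Lemma \ref{unsmooth} appears in \cite[Section 2.2]{Zh20}. The splitting of a function by its constant terms is borrowed from the truncation of automorphic forms \cite{Ar,JLR,Zy}. Lemma \ref{smooth} is an infinitesimal form of the wavefront lemma of \cite{EM}. The use of resolution of singularities for volumes follows \cite{BO,CLT}.

\section{Integer points on affine wavefront varieties}

\subsection{Preliminaries}

We use mixing in the following form. It combines property $(\tau)$ \cite{BS,Cl} with the decay of matrix coefficients \cite{CHH}; see \cite[Section 6]{EMV}. The last assertion follows from strong approximation.

\begin{thm}\label{mixing}
Let $\mathbf L$ be a connected semisimple $\Q$-group, $\Lambda\subset L$ a congruence subgroup, and $L_1$ a noncompact simple factor of $L$. There are $k$ and $\delta>0$ with the following property. Let $f_1,f_2$ be smooth functions on $L/\Lambda$ whose derivatives along $L_1$ of order at most $k$ are bounded by $1$. If $f_1$ is orthogonal to the $L_1$-invariant functions, then
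\[
\int_{L/\Lambda}f_1(gy)f_2(y)\,dy\ll\norm{\Ad(g)|_{\fl_1}}^{-\delta}\qquad(g\in L_1).
\]
Every $L_1$-invariant function in $L^2(L/\Lambda)$ is invariant under the $\Q$-simple factor containing $L_1$.
\end{thm}

For a connected reductive subgroup $M\subset G$ with derived algebra $\fl$, put $|x|_M=\max(1,\norm{\Ad(x)^{\pm1}|_\fl})$ for $x\in M$. Write $|x|=|x|_G$. By reduction theory \cite{Bo}, $\Gamma_H$ has a fundamental domain $\cF\subset H^1$ with $\int_\cF|h|^c\,dh<\infty$ for some $c>0$. Hence, for $C\ge c$,
\begin{equation}\label{tail}
\int_\cF\min(1,\ep|h|^C)\,dh\ll\ep^{c/C}.
\end{equation}

\begin{lem}\label{growth}
\begin{enumerate}
\item Let $u\ne0$ be an eigenvector of $H$ in a real representation of $\bG$, and let $W$ be the span of $Gu$. Then $\norm{a_twu}\asymp\norm{a_t|_W}\ge1$ for $w\in\cW$. If $\fg^{(q)}$ acts faithfully on $W$, then $\log\norm{a_t|_W}\gg|t^{(q)}|$.
\item If $X\in\fg$ is tangent to an $\R$-split torus and commutes with $\fh$, then $X\in\fh$.
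\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\lambda$ be a weight of $\mathfrak a$ on $W$ that is maximal for the dominance order. The sum $W'$ of the other weight spaces is $\fp$-stable. If $wu\in W'$, then $gu\in W'$ for all $g$ in the open set $P^\circ wH$. This would then hold for all $g\in G$, which is impossible. So $wu$ has a nonzero component of every maximal weight, and the first claim follows.

The set of weights is invariant under the Weyl group. If $\fg^{(q)}$ acts faithfully, the convex hull of this set therefore contains a neighbourhood of $0$ in $(\mathfrak a\cap\fg^{(q)})^*$. This gives the second claim.

(2) Since $\bH$ is reductive, it is the stabilizer of a vector $u$ in some representation $W$. The element $X$ preserves $W^H$ and is diagonalizable on it. By (1) and \eqref{W}, the $G$-orbit of a nonzero vector of $W^H$ stays away from $0$. So all eigenvalues of $X$ on $W^H$ vanish, and $Xu=0$.
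\end{proof}

The centralizer of $\mathbf S$ is a Levi subgroup of a parabolic $\Q$-subgroup. By Lemma \ref{growth}(2), its maximal $\Q$-split central torus is $\mathbf S$ itself. Hence $\fs=\bigoplus\fs^{(q)}$, and the weights of $\fs$ on $\fg$ cut $\fs$ into finitely many simplicial chambers \cite{BT}.

Let $\cC=\{\beta_1\ge0,\dots,\beta_r\ge0\}$ be a closed chamber, with simple roots $\beta_i$, and put $[r]=\{1,\dots,r\}$. For $K\subset[r]$ we define:
\begin{itemize}
\item $\fs_K=\bigcap_{i\in K}\ker\beta_i$, and $\mathbf M_K$ is its centralizer;
\item $\fn_K$ is the sum of the weight spaces of weights $-\sum n_i\beta_i$, with all $n_i\ge0$ and $n_i>0$ for some $i\notin K$.
\end{itemize}
Then $\mathbf Q_K=\mathbf M_K\mathbf N_K$ is a parabolic $\Q$-subgroup. We have $H\subset M_K$, and $\fs_K$ is the $\Q$-split part of the centre of $\fm_K$. Elements of $e^{\cC}$ contract $\fn_K$.

\subsection{From equidistribution to counting}\label{s-count}

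We derive the two expansions in Theorem \ref{count} from Theorem \ref{holder}. The remaining assertions about $p$ are proved in Section \ref{s-order}.

\begin{lem}\label{unsmooth}
Let $n$ and $n_\ep$, for $0<\ep<1$, be nonnegative functions with $n_\ep(e^{-\ep}T)\le n(T)\le n_\ep(e^\ep T)$. Suppose that, uniformly in $\ep$ and $T\ge1$,
\[
n_\ep(T)=T^\sigma p_\ep(\log T)+O(\ep^{-C}T^{\sigma-\delta}),
\]
where the $p_\ep$ are polynomials of degree at most $D$. Then $n(T)=T^\sigma p(\log T)+O(T^{\sigma-\delta'})$ for a polynomial $p$ and some $\delta'>0$.
\end{lem}

\begin{proof}
Fixing one $\ep$ shows that $n(T)\ll T^\sigma(\log T)^D$ for $T\ge2$. Since $n_\ep(T)\le n(e^\ep T)$, the same bound holds for $n_\ep$, uniformly in $\ep$.

Let $U=2^j\ge2$ and $\ep_j=e^{-\xi U}$, where $\xi=\delta/(2C+2)$. Then $\ep_j^{-C}e^{-\delta u}\le\ep_j$ for $u\ge U/2$. So $p_{\ep_j}\ll U^D$ on $[U/2,4U]$. As the degree is bounded, the derivative of $p_{\ep_j}$ satisfies the same bound. The two-sided inequality now gives
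\[
e^{-\sigma u}n(e^u)=p_{\ep_j}(u)+O(U^De^{-\xi U})\qquad(U\le u\le3U).
\]
Thus $p_{\ep_{j+1}}-p_{\ep_j}\ll U^De^{-\xi U}$ on $[2U,3U]$, and the coefficients of this difference satisfy the same bound. Hence $p_{\ep_j}$ converges to a polynomial $p$, and the coefficients of $p-p_{\ep_j}$ are $O(e^{-\xi U/2})$. For $U\le u\le2U$ we get $e^{-\sigma u}n(e^u)=p(u)+O(e^{-\xi u/5})$.
\end{proof}

For a bounded function $\Phi$ of bounded support, unfolding gives
\begin{equation}\label{unfold}
\int_Y\vp(g\Gamma)\sum_{\gamma\in\Gamma/\Gamma_H}\Phi(\norm{g\gamma v})\,dg=\int_{G/H}F_\vp(g)\,\Phi(\norm{gv})\,dm .
\end{equation}
Choose $\vp_\ep\ge0$ of integral one, with $\norm{\vp_\ep}_k\ll\ep^{-C}$, supported on cosets $g\Gamma$ for which $g^{\pm1}$ has operator norm at most $e^{\ep/2}$ on $V$. Choose a smooth decreasing function $\Phi_\ep$, equal to $1$ on $[0,1]$ and to $0$ on $[e^{\ep/2},\infty)$, whose $j$-th derivative is $O(\ep^{-j})$. Let $n_\ep(T)$ be \eqref{unfold} with $\vp=\vp_\ep$ and $\Phi=\Phi_\ep(\cdot/T)$. Then $n_\ep(e^{-\ep}T)\le N(T)\le n_\ep(e^\ep T)$.

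By Theorem \ref{holder} and Proposition \ref{zeta}, the function
\[
\zeta_\ep(\tau)=\int_{G/H}F_{\vp_\ep}(g)\norm{gv}^{-\tau}\,dm
\]
continues meromorphically to $\Re\tau\ge\sigma-\delta$. Its only possible pole is at $\sigma$ and has bounded order. Away from this pole it is $O(\ep^{-C}(1+|\tau|))$ in the strip $\sigma-\delta\le\Re\tau\le\sigma+1$. If $\sigma>0$ we take $\delta<\sigma$.

The Mellin transform $\widehat\Phi_\ep$ is holomorphic except for a simple pole at $0$. Away from $0$ it is $O(\ep^{-2}|\tau|^{-3})$ in vertical strips. In the formula
\[
n_\ep(T)=\frac1{2\pi i}\int_{\Re\tau=\sigma+1}\zeta_\ep(\tau)\widehat\Phi_\ep(\tau)T^\tau\,d\tau,
\]
we move the contour to $\Re\tau=\sigma-\delta$. This gives the hypothesis of Lemma \ref{unsmooth}, and hence the expansion of $N(T)$. The same argument with the constant function $1$ in place of $F_{\vp_\ep}$ gives the expansion of $m(B_T)$. We have $p_0\ne0$ because $m(B_T)\gg T^\sigma$ by Proposition \ref{zeta}.

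\begin{rmk}
Centring $\vp_\ep$ at $g\Gamma$ gives an expansion $T^\sigma p_g(\log T)+O(T^{\sigma-\delta})$ for the orbit $g\Gamma v$, locally uniformly in $g$. The polynomial $p_g$ is a locally uniform limit of polynomials that depend continuously on $g$. So the coefficients of the smoothed count, which a priori are only distributions in $\vp$, are continuous functions on $Y$. For $\mathrm{SL}_2$, this is the step for which \cite{Zh26} uses Eisenstein series.
\end{rmk}

\subsection{H\"older continuity and effective equidistribution}\label{s-holder}

Write $\partial_\alpha=\partial/\partial t_\alpha$, so that $\partial_\alpha F_\vp(a_tw)=F_{\varpi_\alpha\vp}(a_tw)$. The following estimate is the main step. It is proved in Section \ref{s-levi}.

\begin{prop}\label{key}
For $w\in\cW$, $\alpha\in\Delta$ and $\vp\in C_c^\infty(Y)$ supported in $\sK$,
\[
F_\vp(a_tw)\ll_\sK\norm{\vp}_0\prod_q(1+|t^{(q)}|)^{r_q},\qquad
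\partial_\alpha^{\,r+1}F_\vp(a_tw)\ll_\sK\norm{\vp}_k(1+|t|)^re^{-\delta t_\alpha}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{holder} assuming Proposition \ref{key}]
Put $f(t)=F_\vp(\omega a_tw)$. Apply the proposition to $\vp(\omega\,\cdot)$ and its derivatives. We see that every derivative of $f$ in $t$ and $\omega$ satisfies the same two bounds, with higher norms of $\vp$. Let $e_\alpha$ be the coordinate vectors, and define commuting operators by
\[
\cR_\alpha f(t)=\frac{(-1)^{r+1}}{r!}\int_0^\infty u^r\,\partial_\alpha^{\,r+1}f(t+ue_\alpha)\,du .
\]
They commute with derivatives, and integration by parts gives $\partial_\alpha^{\,r+1}\cR_\alpha f=\partial_\alpha^{\,r+1}f$.

For $I\subset\Delta$ put $\cR_I=\prod_{\alpha\in I}\cR_\alpha$ and $|t_I|=\sum_{\alpha\in I}t_\alpha$. The derivative $\prod_{\alpha\in I}\partial_\alpha^{\,r+1}f$ can be bounded using the largest $t_\alpha$ with $\alpha\in I$. After changing $k$ and $\delta$, this gives
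\[
\cR_If(t)\ll_\sK\norm{\vp}_k(1+|t|)^re^{-\delta|t_I|}.
\]
Now write
\[
f=\sum_{I\subset\Delta}f_I,\qquad f_I=\cR_I\prod_{\alpha\notin I}(1-\cR_\alpha)f=\sum_{I'\supset I}\pm\,\cR_{I'}f .
\]
The function $f_I$ satisfies the bound just given for $\cR_If$. It is a polynomial of degree at most $r$ in each $t_\alpha$ with $\alpha\notin I$. Interpolating at the points $t_\alpha\in\{0,\dots,r\}$, we find that its coefficients $b(\omega,t_I)$ are $\ll_\sK\norm{\vp}_ke^{-\delta|t_I|}$, with a smaller $\delta<1$. The same holds for their first derivatives in $\omega$ and $t_I$.

In the variables $y_\alpha=e^{-t_\alpha}$ we get $\partial b/\partial y_\alpha\ll_\sK\norm{\vp}_k\,y_\alpha^{\delta-1}$. So $b$ extends to a $\delta$-H\"older function on $\Omega\times[0,1]^I$, with the required norm.
\end{proof}

\subsection{Effective equidistribution: the cuspidal directions}\label{s-cusp}

\subsubsection{Smoothing}

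\begin{lem}\label{smooth}
Let $R\subset G$ be a closed connected subgroup and $\eta\in C_c^\infty(R)$. Let $\mathfrak e\subset\fg$ be a subspace with $\fg=\mathfrak r+\mathfrak e$. Using a left Haar measure, put
\[
\vp^g(x)=\int_R\eta(h)\vp(ghx)\,dh .
\]
Then $\norm{\vp^g}_k\ll\norm{\vp}_k$ for every $k$, uniformly over any set of $g$ on which $\Ad(g)|_{\mathfrak e}$ is bounded.
\end{lem}

\begin{proof}
For $X\in\fg$ write $\Ad(h)X=\sum b_i(h)X_i+\sum b_j'(h)X_j'$, with fixed $X_i\in\mathfrak e$ and $X_j'\in\mathfrak r$ and smooth coefficients. Integrating by parts along $R$ gives
\[
X\vp^g(x)=\sum_i\int_R(\eta b_i)(h)\,\big((\Ad(g)X_i)\vp\big)(ghx)\,dh-\sum_j\int_RX_j'(\eta b_j')(h)\,\vp(ghx)\,dh .
\]
Each term has the same form as $\vp^g$, and $\Ad(g)X_i$ is bounded. The lemma follows by induction on $k$.
\end{proof}

Fix $w\in\cW$ and a function $\eta\ge0$ in $C_c^\infty(H)$ of integral one. Put $\vp_t=\vp^{a_tw}$. The lemma, with $\mathfrak e=\Ad(w^{-1})\fp$, and the invariance of the measure on $H/\Gamma_H$ give
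\begin{equation}\label{smoothed}
\norm{\vp_t}_k\ll\norm{\vp}_k,\qquad F_\vp(a_tw)=\int_\fs\int_\cF\vp_t(e^sh)\,dh\,ds .
\end{equation}

\subsubsection{Constant terms}

Fix a chamber $\cC$. For a function $f$ on $G/(\Gamma\cap Q_\emptyset)$, let $E_Kf(g)$ be the average of $f(gn)$ over $n\in N_K/(\Gamma\cap N_K)$. Put $E^i=E_{[r]\setminus\{i\}}$.

Each $N_K$ is normal in $Q_\emptyset$, and $N_K$ is the product of the groups $N_{[r]\setminus\{i\}}$ with $i\notin K$. So the $E^i$ are commuting projections, and $E_K=\prod_{i\notin K}E^i$. They commute with left translations and do not increase $\norm{\cdot}_k$. For $J\subset[r]$ put
\[
\Pi_J=E_J\prod_{j\in J}(1-E^j).
\]
Then $\sum_J\Pi_J=1$, and $\Pi_J=\Pi_JE_K$ whenever $K\supset J$.

\begin{lem}\label{cusp}
Let $s\in\cC$ and $h\in H^1$.
\begin{enumerate}
\item For $j\in J$ we have $\Pi_Jf(e^sh)\ll\norm{f}_1\,|h|\,e^{-\beta_j(s)}$.
\item If $a_twh'e^shn\Gamma\in\sK$ for some $h'\in\supp\eta$ and $n\in N_\emptyset$, then $|s^{(q)}|\ll_\sK1+|t^{(q)}|$ for every $q$.
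\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to bound $(1-E^j)f$. Let $n=e^X$ lie in a bounded fundamental domain for $N_{[r]\setminus\{j\}}$. Then $e^shn=\exp(\Ad(e^sh)X)\,e^sh$, and $\norm{\Ad(e^sh)X}\ll|h|e^{-\beta_j(s)}$.

(2) We may assume $r_q>0$. Let $u$ be a rational vector spanning the top exterior power of $\fn_\emptyset\cap\fg^{(q)}$. The orbit $\Gamma u$ lies in a lattice, so $\norm{gu}\gg_\sK1$ whenever $g\Gamma\in\sK$. The element $hn$ fixes $u$, and $\norm{e^su}\ll e^{-c|s^{(q)}|}$. Therefore $1\ll_\sK e^{C|t^{(q)}|-c|s^{(q)}|}$.
\end{proof}

\subsection{Effective equidistribution: the Levi directions}\label{s-levi}

\subsubsection{Pointwise decay}

A bound on derivatives turns mixing into a pointwise estimate.

\begin{lem}\label{pointwise}
Let $\mathbf M\subset\bG$ be a connected reductive $\Q$-subgroup. Let $L$ be the derived group of $M$, and $L_1$ a noncompact simple factor of $L$. Let $\psi$ be a smooth function on $M/(\Gamma\cap M)$ which, on each $L$-orbit, is orthogonal to the $L_1$-invariant functions. Let $\mu$ be a fixed compactly supported probability measure on $M$. For $g\in M$ put $f(x)=\int\psi(ghx)\,d\mu(h)$. Then
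\[
f(x)\ll\big(\norm{\psi}_k+\norm{f}_1\big)\,|x|_M^C\,\norm{\Ad(g)|_{\fl_1}}^{-\delta}\qquad(x\in M),
\]
where the norms use derivatives along $M$.
\end{lem}

\begin{proof}
Normalize $\norm{\psi}_k+\norm f_1=1$. Put $\Lambda=\Gamma\cap L$ and $\rho=\norm{\Ad(g)|_{\fl_1}}\ge1$. Let $\theta\ge0$ be a function of integral one on $L$, supported in the $\ep$-ball about the identity, with $\norm\theta_k\ll\ep^{-C}$. Then
\[
f(x)=\int\int_L\theta(l)\,\psi(ghlx)\,dl\,d\mu(h)+O(\ep).
\]
Fix $h$. Write $hx=zl_0$ with $z$ central in $M$ and $l_0\in L$. Write $g=g_2g_1$ with $g_1\in L_1$ and $g_2$ centralizing $L_1$. The inner integral equals
\[
\int_{L/\Lambda}\psi(g_2z\,g_1y)\,\Theta(y)\,dy,\qquad\Theta(l\Lambda)=\sum_{\lambda\in\Lambda}\theta(h^{-1}l\lambda l_0^{-1}h).
\]
If $\lambda$ and $\lambda'$ both contribute to $\Theta(l\Lambda)$, then $|\lambda^{-1}\lambda'|_M\ll|x|_M^2$. The group $\Lambda$ acts on $\fl$ with finite kernel and preserves a lattice. So there are $O(|x|_M^C)$ contributing terms, and $\norm\Theta_k\ll\ep^{-C}|x|_M^C$.

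The function $y\mapsto\psi(g_2zy)$ has bounded derivatives along $L_1$, and is orthogonal to the $L_1$-invariant functions. Theorem \ref{mixing} gives $f(x)\ll\ep+\ep^{-C}|x|_M^C\rho^{-\delta}$. Take $\ep=\rho^{-\delta/(C+1)}$.
\end{proof}

\subsubsection{Trading a derivative in $t$ for a derivative along $H$}

\begin{lem}\label{levi}
Let $K\subset[r]$ and $\alpha\in\Delta$. There is an element $Z\in\fs_K+\fh^1$, central in $\fm_K$ and independent of $t$ and $\vp$, such that
\[
E_K\big((\varpi_\alpha\vp)_t-Z\vp_t\big)(x)\ll\norm{\vp}_k\,|x|_{M_K}^C\,e^{-\delta t_\alpha}\qquad(x\in M_K).
\]
\end{lem}

\begin{proof}
Write $M=M_K$. Any two real parabolic subgroups contain a common maximal split torus \cite{BT}. So there is $n_1$ in the unipotent radical of $P$ with $n_1An_1^{-1}\subset wQ_Kw^{-1}$. The Levi subgroups of $Q_K$ are conjugate under $N_K$. We can therefore write
\[
w=n_1w'n_2,\qquad n_2\in N_K,\qquad A':=w'^{-1}Aw'\subset M .
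\]
Then $a_tw=b\,a'n_2$, where $a'=w'^{-1}a_tw'\in M$, and where $b=(a_tn_1a_t^{-1})w'$ is bounded.

Put $\varpi'=\Ad(w'^{-1})\varpi_\alpha$. The vector $\Ad(n_1)\varpi_\alpha-\varpi_\alpha$ lies in the sum of the negative root spaces whose roots involve $\alpha$. Applying $\Ad(a_t)$ gives
\begin{equation}\label{almost}
\Ad(b)\varpi'=\varpi_\alpha+O(e^{-t_\alpha}).
\end{equation}

Decompose $\varpi'=Z+\sum_jX_j$, with $Z$ central in $\fm$ and $X_j$ in the simple ideals $\fl_j$ of $\fm$. Since $A'$ is a maximal split torus of $M$, we have $Z\in\mathfrak a'$. Lemma \ref{growth}(2) then gives $Z\in\fh$. The centre of $\fm$ is the sum of $\fs_K$ and the Lie algebra of a $\Q$-anisotropic torus. The anisotropic component of $Z$ lies in $\fh$, so it is tangent to a $\Q$-anisotropic subtorus of $\bH$. Thus $Z\in\fs_K+\fh^1$.

Put $\psi(x)=E_K\vp(bx)$ for $x\in M$. This is a function on $M/(\Gamma\cap M)$ with $\norm\psi_k\ll\norm\vp_k$. The function $E_K\vp$ is right $N_K$-invariant, and $M$ normalizes $N_K$. So for $X\in\fm$ and $x\in M$,
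\begin{gather}
E_K\vp_t(x)=\int_H\eta(h)\,\psi(a'hx)\,dh,\notag\\
E_K\big((\Ad(b)X)\vp\big)_t(x)=\int_H\eta(h)\,(X\psi)(a'hx)\,dh .\label{onM}
\end{gather}
For $X=Z$, the right side of \eqref{onM} equals $E_K(Z\vp_t)(x)$, because $Z$ commutes with $a'h$. By \eqref{almost}, it remains to bound \eqref{onM} for each nonzero $X=X_j$.

Some root of $\mathfrak a'$ in $\fl_j$ is positive on $\varpi'$. It corresponds to a positive root of $\mathfrak a$ that involves $\alpha$. Hence $L_j$ is noncompact, and $\norm{\Ad(a')|_{\fl_j}}\ge e^{t_\alpha}$. The function $X_j\psi$ is a derivative along $L_j$, so on each orbit of the derived group it is orthogonal to the $L_j$-invariant functions. By \eqref{smoothed}, the left side of \eqref{onM} has $\norm\cdot_1$-norm $O(\norm\vp_2)$. Lemma \ref{pointwise} now gives the required bound.
\end{proof}

\subsubsection{Proof of Proposition \ref{key}}

The first bound follows from \eqref{smoothed} and Lemma \ref{cusp}(2), applied in each chamber.

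For the second bound, fix $\alpha$ and a chamber $\cC$. For $J\subset K\subset[r]$ define
\[
\cC_{J,K}=\{s\in\cC:\beta_i(s)=0\text{ for }i\in K\setminus J\},\qquad
I_{J,K}(\vp)=\int_{\cC_{J,K}}\int_\cF\Pi_J\vp_t(e^sh)\,dh\,ds .
\]
The measure on $\cC_{J,K}$ is Lebesgue measure in the remaining coordinates $\beta_i$, and is the unit mass if $\cC_{J,K}$ is a point. By Lemma \ref{cusp}(2), the integrand vanishes unless $|s|\ll_\sK1+|t|$. By \eqref{smoothed}, $F_\vp(a_tw)$ is a fixed linear combination of the numbers $I_{J,J}(\vp)$, taken over all chambers and all $J$.

Let $Z$ be given by Lemma \ref{levi}, and let $s_K\in\fs_K$ be its component in $\fs$. We claim that
\begin{equation}\label{recursion}
I_{J,K}(\varpi_\alpha\vp)=-\sum_{i\notin K}\beta_i(s_K)\,I_{J,K\cup\{i\}}(\vp)+O_\sK\big(\norm\vp_k(1+|t|)^re^{-\delta t_\alpha}\big).
\end{equation}

Put $f=(\varpi_\alpha\vp)_t-Z\vp_t$, so that $\norm f_1\ll\norm\vp_2$ by \eqref{smoothed}. Let $s\in\cC_{J,K}$ and $h\in\cF$. Let $\beta$ be the largest of the numbers $\beta_j(s)$ with $j\in J$, and put $\beta=0$ if $J=\emptyset$. Lemma \ref{cusp}(1) gives
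\[
\Pi_Jf(e^sh)\ll\norm\vp_2\,|h|\,e^{-\beta}.
\]
On the other hand, $\Pi_Jf=\Pi_JE_Kf$ and $N_\emptyset=(N_\emptyset\cap M_K)N_K$. So $\Pi_Jf(e^sh)$ is a signed sum of averages of $E_Kf(e^shn)$, with $n$ in a fixed compact subset of $N_\emptyset\cap M_K$. The weights of $\fs$ on $\fm_K$ are combinations of the $\beta_i$ with $i\in K$, and each of these $\beta_i(s)$ lies in $[0,\beta]$. Hence $|e^shn|_{M_K}\ll e^{C\beta}|h|$, and Lemma \ref{levi} gives
\[
\Pi_Jf(e^sh)\ll\norm\vp_k\,|h|^C\,e^{C\beta-\delta t_\alpha}.
\]
Use the first bound if $\beta\ge\delta t_\alpha/(2C)$, and the second otherwise. Together with the trivial bound, this gives $\Pi_Jf(e^sh)\ll\norm\vp_k\min(1,|h|^Ce^{-\delta't_\alpha})$ for some $\delta'>0$. By \eqref{tail} and the restriction on $|s|$, the integral of $\Pi_Jf$ over $\cC_{J,K}\times\cF$ is absorbed in the error term of \eqref{recursion}.

It remains to integrate $\Pi_J(Z\vp_t)$. The $\fh^1$-component of $Z$ contributes zero, because the measure on $H^1/\Gamma_H$ is invariant. The component $s_K$ differentiates the function $s\mapsto\int_\cF\Pi_J\vp_t(e^sh)\,dh$ in the direction $s_K$. This direction moves only the coordinates $\beta_i$ with $i\notin K$, and the facet $\beta_i=0$ of $\cC_{J,K}$ is $\cC_{J,K\cup\{i\}}$. The fundamental theorem of calculus gives \eqref{recursion}.

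Finally, apply \eqref{recursion} repeatedly, starting from $I_{J,J}(\varpi_\alpha^{r+1}\vp)$. Each step removes one derivative and enlarges $K$. For $K=[r]$ the sum is empty. After at most $r+1$ steps only error terms remain, which proves the proposition.\qed

\subsection{The order of magnitude}\label{s-order}

We complete the proof of Theorem \ref{count}. We will find $\vp\ge0$ in $C_c^\infty(Y)$ with $F_\vp\asymp\ell$. Then \eqref{unfold} gives
\[
N(T/C)\ll\int_{B_T}\ell\,dm\ll N(CT).
\]
Since $\ell\gg1$ and $m(B_T)\gg T^\sigma$, this shows that $p\neq0$. Hence $N(CT)\asymp N(T)\asymp\int_{B_T}\ell\,dm$.

A nonzero rational vector in $\fs^{(q)}$ is $H$-fixed, and its $G$-orbit spans $\fg^{(q)}$. So Lemma \ref{growth}(1) gives
\[
\ell(\omega a_tw)\asymp\prod_q(1+|t^{(q)}|)^{r_q}.
\]
The bound $F_\vp\ll\ell$ now follows from Proposition \ref{key}.

For the lower bound, let $\chi$ be a smooth function on $Y$ with bounded derivatives, invariant under all the $\Q$-simple factors except $G^{(q)}$. By the last assertion of Theorem \ref{mixing}, $\chi-\int_Y\chi$ is orthogonal to the invariants of each noncompact simple factor of $G^{(q)}$. Apply Lemma \ref{pointwise} with $M=G$, using the simple factor that carries the largest coordinate of $t^{(q)}$. With \eqref{smoothed}, this gives
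\begin{equation}\label{mean}
\chi_t(x)=\int_Y\chi+O\big(\norm\chi_k\,|x|^C\,e^{-\delta|t^{(q)}|}\big)\qquad(x\in G).
\end{equation}
If $G^{(q)}$ is compact, then $|t^{(q)}|=0$ and \eqref{mean} is trivial.

Let $q_0$ be the number of $\Q$-simple factors, and let $\sK_0\subset Y$ be a large compact set. For each $q$, choose such a function $\chi^{(q)}$ with values in $[0,1]$, equal to $0$ on $\sK_0$, and equal to $1$ outside a set that is compact modulo the other factors. By convolving an indicator function with a fixed bump function, we can keep $\norm{\chi^{(q)}}_k$ bounded independently of $\sK_0$. The lattice $\Gamma$ is commensurable with a product, so $\vp=\prod_q(1-\chi^{(q)})$ has compact support.

Let $h$ range over a fixed compact subset of $\cF$ of positive measure. Let $|s^{(q)}|\le c(1+|t^{(q)}|)$ for all $q$, with $c$ small. The value $\chi^{(q)}_t(e^sh)$ depends on $s$ only through $s^{(q)}$. By \eqref{mean}, there is $t_0$, independent of $\sK_0$, such that
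\[
\chi^{(q)}_t(e^sh)\le\int_Y\chi^{(q)}+\frac1{4q_0}\qquad\text{if }|t^{(q)}|\ge t_0 .
\]
Now take $\sK_0$ so large that $\int_Y\chi^{(q)}\le1/(4q_0)$, and that $\chi^{(q)}_t(e^sh)=0$ whenever $|t^{(q)}|\le t_0$. Then $\vp_t(e^sh)\ge1/2$ for all these $s$ and $h$. By \eqref{smoothed}, $F_\vp(a_tw)\gg\prod_q(1+|t^{(q)}|)^{r_q}$. Replacing $\vp$ by a function $\vp'\ge0$ with $\vp'(\omega x)\ge\vp(x)$ for all $\omega\in\Omega$, we get $F_{\vp'}\gg\ell$.

Finally, let $\bG$ be $\Q$-simple. Since $\log\norm{\omega a_twv}\ll1+|t|$, we have $\ell(gH)\gg(\log(2+\norm{gv}))^r$. The reverse bound also holds. Indeed, for a Euclidean norm, $\sup_{B_T}\norm{\Ad(g)|_\fs}$ is a semialgebraic function of $T$, and so grows at most polynomially.

By the Borel density theorem, the noncompact space $G/H$ has infinite volume. The expansion of $m(B_T)$ then gives $m(B_T\setminus B_{\sqrt T})\gg m(B_T)$. Therefore $\int_{B_T}\ell\,dm\asymp(\log T)^rm(B_T)$, and $\deg p=\deg p_0+r$.\qed

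\appendix

\section{Volume asymptotics}\label{appendixA}

\begin{prop}\label{zeta}
There are a rational number $\sigma\ge0$, an integer $D$ and $\delta>0$ such that $m(B_T)\gg T^\sigma$ and the following holds. Let $F$ be a function on $G/H$ with an expansion as in Theorem \ref{holder}, whose coefficients have $\kappa$-H\"older norm at most $1$. Then
\[
\zeta(\tau)=\int_{G/H}F(g)\norm{gv}^{-\tau}\,dm
\]
converges absolutely for $\Re\tau>\sigma$, and continues meromorphically to a neighbourhood of $\Re\tau\ge\sigma-\delta$. Its only possible pole there is at $\sigma$, of order at most $D$. Moreover $\zeta(\tau)\ll1+|\tau|$ for $\sigma-\delta\le\Re\tau\le\sigma+1$ and $|\tau-\sigma|\ge\delta$.
\end{prop}

\begin{proof}
\emph{Step 1: monomial charts.} Let $n=\dim G/H$, and enlarge $\Omega$ to a compact semialgebraic set; the proof of Theorem \ref{holder} applies to any compact $\Omega$. By semialgebraic choice \cite[Chapter 6]{vdD}, there are semialgebraic sets $\Sigma_w\subset\Omega\times\{a_t\}$ such that the maps $(\omega,a)\mapsto\omega awH$ give a bijection $\bigsqcup_w\Sigma_w\to G/H$. We may ignore subsets of dimension less than $n$, as their images are null.

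Let $\mathbf Z$ be an $n$-dimensional component of the Zariski closure of $\Sigma_w$ in $\bG\times\mathbf A$. The map $\mathbf Z\to\bG/\bH$ is finite-to-one on an $n$-dimensional semialgebraic set, so it is dominant. The invariant volume form therefore pulls back to a nonzero rational $n$-form on $\mathbf Z$. Consider this form together with the following functions, omitting those that vanish identically:
\begin{itemize}
\item the polynomials defining $\Sigma_w$;
\item the matrix entries of $\omega$, and the roots $e^{t_\alpha}$;
\item the coordinates of $z=\omega awv$, and its squared Euclidean length $|z|^2$.
\end{itemize}
By Hironaka's theorem \cite{Hi}, $\mathbf Z$ has a smooth projective model on which all their divisors lie in one simple normal crossings divisor, and which is isomorphic to an open subset of $\mathbf Z$ off that divisor.

Cover the real points of this model by finitely many coordinate cubes. On each closed cube, every item above is a monomial times a nonvanishing analytic function. Each open orthant of a cube is either contained in $\Sigma_w$ or disjoint from it. With a smooth partition of unity, $\zeta$ becomes a finite sum of integrals over orthants $y\in(0,1)^n$ contained in the sets $\Sigma_w$.

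A monomial that is bounded on an orthant has nonnegative exponents. So $\omega$, $e^{-t_\alpha}$ and $z/|z|$ extend to H\"older functions on $[0,1]^n$. Each $t_\alpha$ is a linear form in the $\log y_i$ plus a smooth function. Also $|z|\gg1$ by Lemma \ref{growth}(1). Consequently
\[
dm=b_0(y)\prod_iy_i^{-\mu_i}\frac{dy_i}{y_i},\qquad\norm z=b(y)\prod_iy_i^{-d_i},
\]
where $\mu_i\in\Z$ and $d_i\in\frac12\Z_{\ge0}$, and $b_0,b$ are positive H\"older functions on $[0,1]^n$.

\emph{Step 2: the exponent.} Consider the region where $y_j\ge1/2$ for all $j\ne i$. If $d_i=0$, this region lies in a ball. Balls have finite measure, so $\mu_i<0$. If $d_i>0$, the same region shows that $m(B_T)\gg T^{\mu_i/d_i}$. Let $\sigma$ be the largest of $0$ and the ratios $\mu_i/d_i$ with $d_i>0$, over all orthants. Then $m(B_T)\gg T^\sigma$.

\emph{Step 3: continuation.} By the expansion of $F$, the function $\zeta(\tau)$ is a finite sum of integrals
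\[
\int_{(0,1)^n}f_\tau(y)\prod_i(\log y_i)^{\nu_i}\,y_i^{d_i\tau-\mu_i}\,\frac{dy_i}{y_i},\qquad f_\tau=f\,b^{-\tau}.
\]
Here the $\nu_i$ are bounded, and $f$ has bounded $\kappa'$-H\"older norm for some fixed $\kappa'>0$. These integrals converge absolutely for $\Re\tau>\sigma$. In a vertical strip, the H\"older norm of $f_\tau$ is $O(1+|\tau|)$.

Let $\rho_i$ be the operator that sets $y_i=0$. Write
\[
f_\tau=\sum_{I\subset\{1,\dots,n\}}f_{\tau,I},\qquad f_{\tau,I}=\prod_{i\in I}(1-\rho_i)\prod_{i\notin I}\rho_i\,f_\tau .
\]
The function $f_{\tau,I}$ depends only on the $y_i$ with $i\in I$. For each such $i$ it is $O((1+|\tau|)y_i^{\kappa'})$, so it is $O((1+|\tau|)\prod_{i\in I}y_i^{\kappa'/n})$. The integral over these variables is therefore holomorphic and $O(1+|\tau|)$ for $\sigma-2\delta<\Re\tau\le\sigma+1$, if $\delta$ is small.

Each variable $y_i$ with $i\notin I$ contributes the factor $(-1)^{\nu_i}\nu_i!\,(d_i\tau-\mu_i)^{-\nu_i-1}$. We take $\delta$ so small that no ratio $\mu_i/d_i$ lies in $[\sigma-2\delta,\sigma)$. The proposition follows.
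\end{proof}

\section{The second order term for symmetric varieties}\label{appB}

We prove Theorem \ref{explicit}. So $\bG$ is $\Q$-simple, $\bH$ is symmetric, and $r>0$.

\subsection{Structure}

Write $\fg=\fh\oplus\fv$ according to the involution, and let $\fv=\bigoplus\fv_\lambda$ be the weight decomposition for $\fs$. The bracket $[\fv_\lambda,\fv_\mu]$ lies in $\fh$ and has weight $\lambda+\mu$, so it vanishes unless $\mu=-\lambda$. For a nonzero weight $\lambda$, the space $\fv_\lambda+\fv_{-\lambda}+[\fv_\lambda,\fv_{-\lambda}]$ is therefore an ideal defined over $\Q$, and equals $\fg$. Hence $r=1$ and $\fg=\fn^-\oplus\fh\oplus\fn^+$, as claimed in the introduction. We have $e^su_\pm=e^{\mp ds}u_\pm$.

\subsection{Regularized integrals}

Let $E_\pm$ be the constant term operator along $N^\pm$, and put
\[
\vp_\pm(g)=\int_\cF E_\pm\vp(gh)\,dh .
\]
This function is right invariant under $H^1N^\pm$. We claim that
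\begin{equation}\label{horo}
\vp_\pm(g)=\int_Y\vp+O\big(\norm\vp_k\norm{gu_\pm}^{-\delta}\big).
\end{equation}
We treat the sign $+$. Since $G/HN^+$ is compact, we may assume $g=e^s$. We may also assume $s\le0$, as the claim is trivial otherwise.

Apply Lemma \ref{smooth} with $R=H^1N^+$, $\mathfrak e=\fh+\fn^-$, and a nonnegative bump function of integral one on $R$. This smoothing does not change $\vp_+(e^s)$. By Lemma \ref{pointwise} with $M=G$, the smoothed function equals $\int_Y\vp+O(\norm\vp_k\min(1,|x|^Ce^{-\delta|s|}))$ at $x$. Integrating over $x=hn$ and using \eqref{tail} gives \eqref{horo}.

As in Lemma \ref{cusp}(2), $\vp_\pm(ge^s)=0$ when $\pm s$ is large. So we may define
\[
\sE^\pm(g)=\int_\R\Big(\vp_\pm(ge^s)-\mathbf 1_{\pm s<0}\int_Y\vp\Big)ds,\qquad
\sD^\pm_\vp(g)=\sE^\pm(g)-\frac1d\log\norm{gu_\pm}\int_Y\vp .
\]
A change of variable gives $\sE^\pm(ge^s)=\sE^\pm(g)\mp s\int_Y\vp$. Hence $\sE^++\sE^-$ is right $H$-invariant, and $\sD_\vp^\pm$ is right $HN^\pm$-invariant. These functions are smooth, since differentiating $\sE^\pm$ on the left amounts to differentiating $\vp$. By \eqref{horo},
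\begin{equation}\label{half}
\int_{\pm s\ge0}\vp_\pm(ge^s)\,ds=\sE^\pm(g)+O\big(\norm\vp_k\norm{gu_\pm}^{-\delta}\big).
\end{equation}

\subsection{Conclusion}

We must show that $F_\vp=\sE^++\sE^-+O(\norm\vp_k\norm{gv}^{-\delta})$. By \eqref{W}, we may assume $g=a_tw$. In \eqref{smoothed}, split the integral into the two ranges $\pm s\ge0$, and write $\vp_t=E_\pm\vp_t+(1-E_\pm)\vp_t$.

By Lemma \ref{cusp}(1) and \eqref{mean}, the value $(1-E_\pm)\vp_t(e^sh)$ is bounded by a constant times
\[
\norm\vp_k\min\big(1,\ |h|e^{-|s|},\ |h|^Ce^{C|s|-\delta|t|}\big)\le\norm\vp_k\min\big(1,\ |h|^Ce^{-\delta'(|s|+|t|)}\big).
\]
By \eqref{tail}, these terms contribute $O(\norm\vp_ke^{-\delta|t|})$, with a smaller $\delta$.

The terms $E_\pm\vp_t$ contribute
\[
\sum_\pm\int_H\eta(h)\int_{\pm s\ge0}\vp_\pm(a_twhe^s)\,ds\,dh .
\]
For $h\in\supp\eta$, Lemma \ref{growth}(1) gives $\norm{a_twhu_\pm}\gg e^{c|t|}$. By \eqref{half} and the $H$-invariance of $\sE^++\sE^-$, this contribution is $(\sE^++\sE^-)(a_tw)+O(\norm\vp_ke^{-\delta|t|})$. Since $\norm{a_twv}\ll e^{C|t|}$, the expansion in Theorem \ref{explicit} follows.

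Finally, let $N_0(T)=\frac1d\int_{B_T}\log(\norm{gu_+}\norm{gu_-})\,dm$. Take $\vp=\vp_\ep$ and $\Phi=\mathbf 1_{[0,T]}$ in \eqref{unfold}. The expansion gives
\[
N(e^{-\ep}T)\le N_0(T)+O_\ep(m(B_T))\le N(e^\ep T).
\]
By Theorem \ref{count}, $m(B_T)=o(N(T))$ and $N(e^{\pm\ep}T)/N(T)\to e^{\pm\sigma\ep}$. Letting $\ep\to0$ gives $N(T)\sim N_0(T)$.\qed

\end{document}
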